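\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate,hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\OO}{\Omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Random evolution families and Harnack's inequality]{Random evolution families, Harnack's inequality and nonadapted data for parabolic SPDEs with measurable coefficients}
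\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider parabolic equations in divergence form with gradient noise whose coefficients are adapted, bounded and merely measurable. We prove that they generate a random evolution family of smoothing Markov operators on the continuous functions, and that Moser's Harnack inequality holds with one random constant for all solutions. The kernels of the evolution family can be singular, so in general there is neither a fundamental solution nor a stochastic flow on $L^2$. As an application we solve the equation for nonadapted initial values in the sense of forward integration.
\end{abstract}

\maketitle

\section{Introduction}

The forward integral of Russo and Vallois \cite{RV} accepts integrands which are not adapted. In the theory of stochastic PDEs such integrands have two main sources. One is an initial value which depends on the future of the noise (see \cite{MZ}). The other is a drift which is itself an adapted process, for then the evolution family $S(t,s)$ in the variation of constants formula is only $\F_t$-measurable. Equations of the second kind were treated by Le\'on and Nualart \cite{LN} with Malliavin calculus, and by Pronk and Veraar \cite{PV15,PV14} with a multiplier theorem for the forward integral (see also \cite{NV}). Both applications presuppose that the linear part of the equation has a solution operator which is defined for each fixed $\omega$.

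In this paper we construct such an operator, and determine its basic properties, for the equation
\begin{equation}\label{eq:SPDE}
du=\nabla\cdot(a\nabla u)\,dt+\sum_{k\geq1}b_k\cdot\nabla u\,dw^k .
\end{equation}
Here the $w^k$ are independent Brownian motions, and $a$ and $b_k$ are predictable functions of $(t,\omega)$ and measurable functions of $x$. The only assumption is that there are $0<\lambda\leq\Lambda$ such that everywhere
\begin{equation}\label{eq:par}
|a\zeta|\leq\Lambda|\zeta|,\qquad \mathcal E(\zeta):=a\zeta\cdot\zeta-\frac12\sum_{k\geq 1}(b_k\cdot\zeta)^2\geq\lambda|\zeta|^2,\qquad \zeta\in\R^d.
\end{equation}

If $b=0$, then $\omega$ is a parameter and the classical theory applies. Solutions are H\"older continuous \cite{Nash}, satisfy Harnack's inequality \cite{Moser}, and are represented by a fundamental solution with Gaussian bounds \cite{Aronson}. If $b\neq0$, the variational theory \cite{KR} gives a solution for each initial value, but only outside a null set which depends on that initial value. It is known since the work of Skorohod \cite{Sk} that the solutions of a linear equation need not combine into a random bounded operator. For equations like \eqref{eq:SPDE}, stochastic flows and fundamental solutions have been obtained when $b$ has several derivatives in space (see \cite{Kunita,Flandoli,PP}). For rough coefficients which are nonrandom and independent of time, Le Jan and Raimond \cite{LR} constructed flows of Markovian operators by Wiener chaos expansion. That method is not available for adapted coefficients.

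Under \eqref{eq:par} alone, Dareiotis and Gerencs\'er \cite{DG15,DG17} proved boundedness, almost sure continuity at each fixed point, and a weak Harnack inequality whose exceptional set depends on the solution. H\"older continuity and a Harnack inequality in probability are known when the noise contains no gradient \cite{HWW,Wang}. Recently Agresti, Sauerbrey and Veraar \cite{ASV} obtained H\"older continuity, with a random exponent, for $b\in C^{3+\delta}$. These regularity results concern one adapted solution at a time. Our results hold for all solutions at once. On the torus $\T^d$ they take the following form.

\begin{theorem}\label{thm:intro}
Assume \eqref{eq:par}. There are operators $S(t,s,\omega)$, $0\leq s\leq t\leq T$, on $C(\T^d)$ such that $S(\cdot,s)f$ is the solution of \eqref{eq:SPDE} with value $f$ at time $s$, and such that for almost all $\omega$ the following assertions hold:
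\begin{enumerate}[{\rm (1)}]
\item $S$ is a strongly continuous evolution family of Markov operators.
\item For all $s<t$, $S(t,s)$ is bounded from $C(\T^d)$ into $C^\alpha(\T^d)$, where $\alpha>0$ depends only on $d,\lambda,\Lambda$.
\item For all $s<t$ there is an $H=H(t,s,\omega)<\infty$ such that
\[\max S(t,s)f\leq H\min S(t,s)f\qquad\text{for all }f\geq0.\]
\end{enumerate}
On the other hand, there are nonrandom, continuous and arbitrarily small $b_1,b_2$ such that, with $a=I$, the kernels of $S(t,0)$ are almost surely singular with respect to Lebesgue measure for all $t>0$.
\end{theorem}

Thus the theorems of Nash and Moser hold pathwise, whereas Aronson's theorem fails. The example also explains the choice of the state space: there is in general no stochastic flow on $L^p(\T^d)$ for any $p<\infty$, not even on the space $L^2$ in which the equation is well-posed.

Assertions (1) and (2) are contained in Theorem \ref{thm:flow}. Assertion (3) is a special case of Theorem \ref{thm:harnack}, which is the full local Harnack inequality, with a constant which is independent of the solution and whose logarithm has all moments. The example is Theorem \ref{thm:singular}. In Theorem \ref{thm:forward} we show that $S(t,0)u_0$ solves \eqref{eq:SPDE} in the forward sense for every random continuous $u_0$. No Malliavin differentiability of $u_0$, $a$ or $b$ is needed. We do not consider lower order or source terms.

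The main difficulty is to pass from one solution to all of them. In Section \ref{sec:local} we bound the expected H\"older norm of a single solution by the $L^1$-norm of its initial value. This step includes, for \eqref{eq:SPDE}, the estimate asked for in \cite[Section 1.2]{ASV}. The $L^1$-norm is additive over partitions of unity, and so the bound becomes a bound for an operator norm. The resulting operator then serves as a barrier for arbitrary local solutions. The same partition argument controls the approximations of the forward integral.

\section{Preliminaries}

Let $(\OO,\F,\P)$ be a complete probability space with a filtration $(\F_t)_{t\geq0}$ satisfying the usual conditions. Let $(w^k)_{k\geq1}$ be independent standard $(\F_t)$-Brownian motions, and fix $T\in(0,\infty)$. The coefficients are defined on $\R_+\times\OO\times\R^d$, are measurable for the product of the predictable and the Borel $\sigma$-algebra, and satisfy \eqref{eq:par}. They are periodic whenever we work on $\T^d=\R^d/\mathbb Z^d$. Functions on $\T^d$ are identified with periodic functions, and $|x-y|$ also denotes the distance on $\T^d$. Suprema, infima and oscillations over subsets of space or space-time are essential ones. Unless stated otherwise, constants $C$ depend only on $d,\lambda,\Lambda,T$ and on their subscripts.

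\subsection{Solutions}

\begin{definition}
Let $O$ be a bounded open subset of $\R^d$, or $O=\T^d$. A \emph{solution on $[s,t]\times O$} is an adapted process $u$ with paths in $C([s,t];L^2(O))\cap L^2(s,t;H^1(O))$ such that for every $\phi\in C_c^\infty(O)$,
\[d\lb u,\phi\rb=-\lb a\nabla u,\nabla\phi\rb\,dt+\sum_{k}\lb b_k\cdot\nabla u,\phi\rb\,dw^k .\]
\end{definition}

By continuity in $L^2$, a bound which holds almost everywhere in a cylinder holds on each of its time slices.

We recall the following from \cite{KR}. For every $\F_s$-measurable $f:\OO\to L^2(\T^d)$ there is a unique solution $u^{s,f}$ on $\T^d$ with $u^{s,f}(s)=f$, and
\begin{equation}\label{eq:L2}
\E\sup_{t\in[s,T]}\|u^{s,f}(t)\|_{L^2}^2+\E\int_s^T\|\nabla u^{s,f}\|_{L^2}^2\,dt\leq C\,\E\|f\|_{L^2}^2 .
\end{equation}
The map $f\mapsto u^{s,f}$ is linear over the $\F_s$-measurable scalars. The same holds on a ball with zero Dirichlet condition.

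The class of equations satisfying \eqref{eq:par} is invariant under translations and parabolic dilations. An estimate for solutions started at time $s$ also applies under $\P(\cdot\,|A)$ for $A\in\F_s$, and hence holds conditionally on $\F_s$. Both facts will be used freely.

\subsection{The energy inequality}

Let $u$ be a solution and let $\chi(t,x)=\chi_1(t)\chi_2(x)$ be smooth with $\chi_2\in C_c^\infty(O)$. For $F\in C^2(\R)$ with $F''$ bounded, It\^o's formula (see \cite[Lemma 3.4]{DG17}) reads
\begin{equation}\label{eq:Ito}
\begin{aligned}
d\int\chi^2F(u)={}&\int\Big(2\chi\partial_t\chi\, F(u)-2\chi F'(u)\,a\nabla u\cdot\nabla\chi-\chi^2F''(u)\mathcal E(\nabla u)\Big)\,dt\\
&+\sum_k\int\chi^2F'(u)\,b_k\cdot\nabla u\,dw^k .
\end{aligned}
\end{equation}
Integrals without limits are taken over space. Let $\Psi\geq0$ be convex and Lipschitz, $v=\Psi(u)$ and $q\geq2$. Suppose that $|u|$ is bounded by a constant, or that $q=2$ and $v=u^+$. Then
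\begin{equation}\label{eq:energy}
\int\chi^2v^q(t)+\lambda\int_s^t\!\!\int\chi^2|\nabla v^{q/2}|^2\leq\int\chi^2v^q(s)+C\int_s^t\!\!\int\big(|\nabla\chi|^2+|\chi\partial_t\chi|\big)v^q+M_t,
\end{equation}
where $M$ is a continuous local martingale with $M_s=0$, and $C$ depends only on $\lambda$ and $\Lambda$. Indeed, for smooth $\Psi$ take $F=\Psi^q$. Then $F''(u)\mathcal E(\nabla u)\geq2\lambda|\nabla v^{q/2}|^2$, and the mixed term in \eqref{eq:Ito} is at most $4\Lambda|\chi||\nabla\chi|v^{q/2}|\nabla v^{q/2}|$. The general case follows by mollifying $\Psi$.

Let $X,A\geq0$ be continuous adapted processes on $[s,t]$, with $A$ nondecreasing, such that $X\leq A+M$ for an $M$ as above. Optional stopping gives Lenglart's inequality
\begin{equation}\label{eq:Leng}
\P(\sup X>x,\ A_t<y)\leq x^{-1}\E(A_t\wedge y),\qquad x,y>0.
\end{equation}
Taking $y=\theta x$ and integrating, one obtains (cf.\ \cite{GS})
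\begin{equation}\label{eq:Leng2}
\E\sup X^\theta\leq\frac{\theta^{-\theta}}{1-\theta}\,\E A_t^\theta\leq(4/\theta)^\theta\,\E A_t^\theta,\qquad 0<\theta\leq\tfrac12 .
\end{equation}

\begin{lemma}[Comparison]\label{lem:comp}
Let $O$ be a ball or $\T^d$, and let $u$ be a solution on $[s,t]\times O$. Let $\OO_0$ be the event that $u(s)\leq0$ and $u^+\in L^2(s,t;H^1_0(O))$. Then $u\leq0$ a.s.\ on $\OO_0$.
\end{lemma}

The event $\OO_0$ need not belong to $\F_s$. On the torus the lemma gives $\inf f\leq u^{s,f}\leq\sup f$.

\begin{proof}
On the torus put $\chi_j=1$. On a ball choose $\chi_j\in C_c^\infty(O)$ with $0\leq\chi_j\uparrow1$, $|\nabla\chi_j|\leq Cj$, and $\chi_j=1$ at distance at least $1/j$ from $\partial O$. By \eqref{eq:energy}, $X^j=\int\chi_j^2(u^+)^2$ satisfies $X^j\leq A^j+M^j$, where
\[A^j_t=\int u^+(s)^2+C\int_s^t\!\!\int|\nabla\chi_j|^2(u^+)^2.\]
By Hardy's inequality and dominated convergence, $A^j_t\to0$ on $\OO_0$. Therefore \eqref{eq:Leng} gives $\limsup_j\P(\{\sup X^j>x\}\cap\OO_0)\leq y/x$ for all $x,y>0$. Now let $y\downarrow0$.
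\end{proof}

\subsection{The forward integral}\label{ss:forward}

For a measurable process $G=(G_k)$ with paths in $L^2(0,T;\ell^2)$ put
\[I^-(G,n)=\sum_{k=1}^nn\int_0^TG_k(s)\big(w^k(s+\tfrac1n)-w^k(s)\big)\,ds.\]
If this sequence converges in probability, then $G$ is called \emph{forward integrable} and the limit is denoted by $\sum_k\int_0^TG_k\,d^-w^k$. If $G$ is adapted, then by \cite[Proposition 3.2]{PV15} it is forward integrable and the limit is the It\^o integral. Moreover, in that case $I^-(G,n)$ is the It\^o integral of $n\one_{[0,1/n]}*(G_1,\dots,G_n,0,\dots)$. The inequalities of Davis and Young then give
\begin{equation}\label{eq:Davis}
\E|I^-(G,n)|\leq C\,\E\|G\|_{L^2(0,T;\ell^2)},\qquad n\geq1 .
\end{equation}

\section{Estimates for a single solution}\label{sec:local}

Lemmas \ref{lem:sup} and \ref{lem:growth} are versions of \cite[Theorems 2.1 and 2.2]{DG17} in which all moments are controlled. We use Moser iteration as in \cite{DG15}, and a logarithmic estimate in the manner of Kruzhkov as in \cite{DG17}. The constants in Lemmas \ref{lem:sup}--\ref{lem:step} do not depend on $T$.

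\begin{lemma}\label{lem:sup}
Let $u$ be a solution on $Q=[s,t]\times B$ with $|u|$ bounded by a constant, and let $v=\Psi(u)$ with $\Psi\geq0$ convex and Lipschitz. Let $Q'=[s',t]\times B'$, where $B'$ is a smaller ball concentric with $B$. Assume that either $s<s'<t$, or $s'=s$ and $v(s)=0$. Then for all $p\in[1,\infty)$,
\[\Big\|\sup_{Q'}v\Big\|_{L^p(\OO)}\leq C_p\Big\|\frac1{|Q|}\int_Qv\Big\|_{L^p(\OO)}.\]
The constant depends on $(Q',Q)$ only through its shape up to parabolic dilations.
\end{lemma}

\begin{proof}
By scaling we may assume that $B$ has radius $1$. Let $Q_\sigma$, $\sigma\in[0,1]$, interpolate linearly between $Q_0=Q'$ and $Q_1=Q$. For $\sigma<\sigma'$ let $\chi$ be a cutoff which equals $1$ on $Q_\sigma$ and vanishes outside $Q_{\sigma'}$, with $|\nabla\chi|^2+|\partial_t\chi|\leq C(\sigma'-\sigma)^{-2}$. If $s'=s$ we take $\chi$ independent of time. In both cases the initial term in \eqref{eq:energy} vanishes.

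Let $q\geq2p$ and $\kappa=1+2/d$. Let $X$ be the left-hand side of \eqref{eq:energy} plus $\int_s^\cdot\!\int|\nabla\chi|^2v^q$. The parabolic Sobolev inequality, applied to $\chi v^{q/2}$, gives $\|v\|_{L^{\kappa q}(Q_\sigma)}^q\leq C\sup X$. By \eqref{eq:energy} and \eqref{eq:Leng2} with $\theta=p/q$,
\[\|v\|_{L^p(\OO;L^{\kappa q}(Q_\sigma))}\leq\big(Cq(\sigma'-\sigma)^{-2}\big)^{1/q}\|v\|_{L^p(\OO;L^q(Q_{\sigma'}))}.\]
We iterate this with the exponents $2p\kappa^j$ and the parameters $\sigma+2^{-j}(\sigma'-\sigma)$. Writing $\varphi(\sigma)=\|\sup_{Q_\sigma}v\|_{L^p(\OO)}$ and $I=\|v\|_{L^p(\OO;L^1(Q))}$, we obtain for some $m=m(d,p)$ that
\[\varphi(\sigma)\leq C_p(\sigma'-\sigma)^{-m}\|v\|_{L^p(\OO;L^{2p}(Q_{\sigma'}))}\leq C_p(\sigma'-\sigma)^{-m}\varphi(\sigma')^{1-\frac1{2p}}I^{\frac1{2p}} .\]
By Young's inequality, $\varphi(\sigma)\leq\frac12\varphi(\sigma')+C_p(\sigma'-\sigma)^{-2pm}I$. Since $\varphi$ is bounded, iteration along $\sigma_j=1-\vartheta^j$, where $\frac12<\vartheta^{2pm}<1$, yields $\varphi(0)\leq C_pI$.
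\end{proof}

\begin{lemma}\label{lem:disp}
Let $f:\T^d\to\R$ be Lipschitz, $u=u^{s,f}$, $y\in\T^d$, $r,h\in(0,1]$ and $p\in[1,\infty)$. Then
\begin{align}
\Big\|\sup_{[s,s+r^2]\times B_r(y)}|u-f(y)|\Big\|_{L^p(\OO)}&\leq C_p\,r\Lip(f),\label{eq:disp1}\\
\Big\|\sup_{[s,s+h]\times\T^d}|u-f|\Big\|_{L^p(\OO)}&\leq C_p\,h^{1/3}\Lip(f).\label{eq:disp2}
\end{align}
\end{lemma}

\begin{proof}
We may assume $p\geq3d$, $\Lip(f)=1$ and $f(y)=0$. Regard $u$ as a function on $\R^d$ and let $\chi(x)=\exp(-(1+|x-y|^2/r^2)^{1/2})$, so that $|\nabla\chi|\leq\chi/r$. Take expectations in \eqref{eq:energy} with $v=|u|$ and $q=p$, first for compactly supported approximations of $\chi$. Gronwall's lemma gives
\[\E\int\chi^2|u(t)|^p\leq C\int\chi^2|f|^p\leq C_pr^{d+p},\qquad t\in[s,s+r^2].\]
Now \eqref{eq:disp1} follows from Lemma \ref{lem:sup} for $v=(|u|-2r)^+$, which vanishes on $B_{2r}(y)$ at time $s$. For \eqref{eq:disp2} take $r=h^{1/2}$ and cover $\T^d$ by $Cr^{-d}$ balls of radius $r$. This gives the bound $C_pr^{1-d/p}\leq C_ph^{1/3}$.
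\end{proof}

\begin{lemma}\label{lem:growth}
Let $u$ be a solution on $[s,s+4r^2]\times B_{4r}(y)$ with $0\leq u\leq1$. Assume that a.s.\ $u(s)=1$ on at least half of $B_r(y)$. Then
\[\xi=-\log\inf_{[s+r^2/2,\,s+4r^2]\times B_{2r}(y)}u\]
satisfies $\|\xi\|_{L^p(\OO)}\leq C_p$ for all $p\in[1,\infty)$.
\end{lemma}

\begin{proof}
We may assume $s=0$, $y=0$ and $r=1$. For small $\delta>0$ put
\[L=\log(1+1/\delta)\geq1,\qquad h=\log\frac{1+\delta}{u+\delta}\in[0,L].\]
Choose $\chi\in C_c^\infty(B_4)$ with $\chi=1$ on $B_3$ and $\int\chi^2\leq|B_3|+\frac14|B_1|$. Then $\int\chi^2h(0)\leq\theta L|B_3|$, where $\theta=1-3^{-d}/4$. The function $F(z)=\log\frac{1+\delta}{z+\delta}$ satisfies $F''=(F')^2$. With $D_t=\int_0^t\!\int\chi^2|\nabla h|^2$, formula \eqref{eq:Ito} therefore gives
\[\int\chi^2h(t)+\frac\lambda2D_t\leq\theta L|B_3|+C+M_t,\qquad\lb M\rb_t\leq C_1D_t .\]
By the exponential supermartingale inequality, $Y=\sup_t(M_t-\frac{\lambda}{4C_1}\lb M\rb_t)$ satisfies $\P(Y>x)\leq e^{-cx}$, where $c=\lambda/(2C_1)$. Moreover,
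\[\int_{B_3}h(t)+\frac\lambda4D_t\leq\theta L|B_3|+C+Y,\qquad t\in[0,4].\]
In particular, the mean of $h(t)$ over $B_3$ is at most $\theta L+C(1+Y)$. By Poincar\'e's inequality, $v=(h-\theta L)^+$ satisfies
\[\int_0^4\!\!\int_{B_3}v\leq C(D_4^{1/2}+1+Y)\leq C(\sqrt L+Y).\]
Since $v$ is a convex function of $u$, Lemma \ref{lem:sup} gives $\|\sup_{[1/2,4]\times B_2}v\|_{L^p(\OO)}\leq C_p\sqrt L$. If $\xi>\log(1/\delta)$, this supremum is at least $(1-\theta)L-\log2$. Hence $\P(\xi>\log(1/\delta))\leq C_pL^{-p/2}$ for all $p$ and all small $\delta$, and the result follows.
\end{proof}

Next we turn to oscillations. The supremum over a cylinder is not known at its initial time, so it cannot be used to normalize an adapted solution. We therefore work on time slices and allow a slow growth in space, a device which is familiar from nonlocal equations (see \cite{Sil}).

Fix $y\in\T^d$. For $0<r\leq\frac12$ put $\psi_r(x)=\max\{1,|x-y|/r\}$ and
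\[Z(t)=\sup_{[s,t]\times\T^d}u^{s,\psi_r}/\psi_r\geq1 .\]
We claim that for all $p<\infty$, $\beta\in(0,1)$ and $t>s$,
\begin{equation}\label{eq:Z}
\|Z(s+r^2)\|_{L^p(\OO)}\leq C_p,\qquad u^{s,\psi_r^\beta}(t)\leq(Z(t)\psi_r)^\beta .
\end{equation}
Indeed, let $(y_j)$ be a maximal $r$-separated subset of $\T^d$. On $[s,s+r^2]\times B_r(y_j)$ we have $\psi_r\geq\frac12\psi_r(y_j)$ and, by \eqref{eq:disp1}, $u^{s,\psi_r}\leq\psi_r(y_j)+\zeta_j$ with $\|\zeta_j\|_{L^p(\OO)}\leq C_p$. Since $\sum_j\psi_r(y_j)^{-p}\leq C_p$ for $p>d$, the first estimate follows. For the second, note that $z\mapsto z^\beta$ is the infimum of countably many affine functions. Hence Lemma \ref{lem:comp} gives $u^{s,\psi_r^\beta}\leq(u^{s,\psi_r})^\beta$.

\begin{lemma}\label{lem:step}
Let $p_0=4(d+4)$. There are $\rho,\beta\in(0,\frac12)$, depending only on $d,\lambda,\Lambda$, with the following property. Let $0<r\leq\frac12$ and $s'=s+(1-\rho^2)r^2$, and let $f$ be $\F_s$-measurable with $|f|\leq\psi_r^\beta$. Then there are $\F_{s'}$-measurable random variables $c$ and $\Theta>0$ such that
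\[|u^{s,f}(s')-c|\leq(\Theta\psi_{\rho r})^\beta,\qquad\E(\Theta^{p_0}\,|\,\F_s)\leq\rho^{d+3}.\]
\end{lemma}

\begin{proof}
After changing the sign of $f$ on a set in $\F_s$, we may assume that $E=\{f\leq0\}\cap B_r(y)$ fills at least half of $B_r(y)$. Then $-\psi_r^\beta\leq f\leq\psi_r^\beta-\one_E$. Write $Z=Z(s')$, $U=u^{s,f}(s')$ and $z=u^{s,\one_E}(s')$. By comparison and \eqref{eq:Z},
\[-(Z\psi_r)^\beta\leq U\leq(Z\psi_r)^\beta-z,\qquad z\geq0 .\]
Put $\e=\beta\log(1/\rho)$, and let $G\in\F_{s'}$ be the event that $Z\leq\rho^{-1/8}$ and $z\geq\e$ on $B_r(y)$. Outside $G$ we take $c=0$ and $\Theta=Z$, which is admissible since $\psi_r\leq\psi_{\rho r}$.

On $G$ we take $c=-\e/2$. Here $Z^\beta\leq e^{\e/8}$. In $B_r(y)$ we have $\psi_r=1$, and so $|U-c|\leq e^{\e/8}-\e/2$. Outside $B_r(y)$ we have $\psi_r=\rho\psi_{\rho r}$, and so
\[|U-c|\leq(e^{\e/8}+\e/2)\psi_r^\beta=(e^{\e/8}+\e/2)e^{-\e}\psi_{\rho r}^\beta .\]
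Both constants equal $1-\frac38\e+O(\e^2)$, which is at most $e^{-\e/4}=\rho^{\beta/4}$ if $\e$ is small. Thus on $G$ we can take $\Theta=\rho^{1/4}$.

By \eqref{eq:Z}, Lemma \ref{lem:growth} and Markov's inequality,
\begin{align*}
\E(\Theta^{p_0}\,|\,\F_s)&\leq\rho^{p_0/4}+\rho^{p_0/4}\E(Z^{3p_0}\,|\,\F_s)+\rho^{-p_0/8}\,\P\Big(\inf_{B_r(y)}z<\e\,\Big|\,\F_s\Big)\\
&\leq C\rho^{d+4}+\frac{C\rho^{-p_0/8}}{\log(1/\e)} ,
\end{align*}
with $C$ independent of $\rho$ and $\beta$. It remains to choose first $\rho$ and then $\beta$ small.
\end{proof}

We write $[u]_{\alpha,t}$ for the $\alpha$-H\"older seminorm of $u$ on $[t,T]\times\T^d$, with respect to the distance $|t_1-t_2|+|x_1-x_2|$. It is zero if $t>T$.

\begin{proposition}\label{prop:L1}
There is an $\alpha\in(0,1)$, depending only on $d,\lambda,\Lambda$, with the following property. For every $s\in[0,T)$ and every nonrandom $0\leq f\in L^\infty(\T^d)$, the solution $u=u^{s,f}$ is a.s.\ continuous on $(s,T]\times\T^d$, and for $\tau\in(0,1]$,
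\[\E[u]_{\alpha,s+\tau}+\E\|\nabla u\|_{L^2((s+\tau,T)\times\T^d)}\leq C\tau^{-(d+1)/2}\|f\|_{L^1}.\]
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $g$ be $\F_s$-measurable with $|g|\leq1$, and let $u=u^{s,g}$. We show that $\E[u]_{\alpha,s+\tau}\leq C\tau^{-1/2}$.

Fix $t_*\in[s+\tau,T]$ and $y\in\T^d$, and put $r_k=\frac12\rho^k\sqrt\tau$ and $t_k=t_*-r_k^2$. Starting from $c_0=0$ and $\Phi_0=1$, apply Lemma \ref{lem:step} successively to $\Phi_k^{-\beta}(u(t_k)-c_k)$, and put $\Phi_{k+1}=\Theta\Phi_k$. This gives $\F_{t_k}$-measurable $c_k$ and $\Phi_k>0$ such that
\[|u(t_k)-c_k|\leq(\Phi_k\psi_{r_k})^\beta,\qquad\E\Phi_k^{p_0}\leq\rho^{k(d+3)}.\]
Let $p=p_0/\beta$. Applying \eqref{eq:Z} once more, conditionally on $\F_{t_k}$, we find
\[\E\Big(\osc_{[t_*-r_k^2,t_*]\times B_{r_k}(y)}u\Big)^p\leq C\rho^{k(d+3)}.\]
For each $k$ we can choose at most $Cr_k^{-d-2}$ cylinders of this form such that any two points of $[s+\tau,T]\times\T^d$ at distance at most $r_k^2/2$ lie in one of them. The largest oscillation $o_k$ over these cylinders satisfies $\E o_k\leq Cr_0^{-(d+2)/p}\rho^{k/p}$. Hence $u$ is a.s.\ continuous there, and with $\alpha=1/(4p)$,
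\[\E[u]_{\alpha,s+\tau}\leq Cr_0^{-2\alpha}+C\sum_{k\geq0}r_k^{-2\alpha}\E o_k\leq Cr_0^{-1}.\]

\emph{Step 2.} Now let $u=u^{s,f}\geq0$. Testing the equation with $\phi=1$ gives $\E\int u(t)=\|f\|_{L^1}$. Let $r^2=\tau/2$. Apply Lemma \ref{lem:sup} with $p=1$ on the cylinders $[s,s+r^2]\times B_{2r}(y_j)$, where $(y_j)$ is a maximal $r$-separated set. Summing over $j$ gives
\[\E\|u(s+\tau/2)\|_\infty\leq C\tau^{-d/2}\|f\|_{L^1}.\]
It remains to apply Step 1 and \eqref{eq:L2} from time $s+\tau/2$, conditionally on $\F_{s+\tau/2}$.
\end{proof}

\section{Evolution family and path regularity}

A \emph{Markov operator} on $C(\T^d)$ is a positive linear operator which fixes the constants. The next theorem is the first main result of the paper.

\begin{theorem}\label{thm:flow}
There are Markov operators $S(t,s,\omega)$, $0\leq s\leq t\leq T$, on $C(\T^d)$ with the following property: for every $s$ and every $\F_s$-measurable $f:\OO\to C(\T^d)$, one has $S(\cdot,s)f=u^{s,f}$ a.s. Moreover, there is a random variable $K\geq1$ with $\E K\leq C$ such that, outside one null set, the following assertions hold for all values of the parameters:
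\begin{enumerate}[{\rm (1)}]
\item $S(s,s)=I$, $S(t,s)S(s,r)=S(t,r)$, and $(t,s)\mapsto S(t,s)$ is strongly continuous.
\item $\|S(t,s)f-f\|_\infty\leq K(t-s)^{1/8}\Lip(f)$.
\item $[S(\cdot,s)f]_{\alpha,s+\tau}\leq K\tau^{-d-3}\|f\|_\infty$ for $\tau\in(0,1]$, with $\alpha$ as in Proposition \ref{prop:L1}.
\end{enumerate}
\end{theorem}

By the Riesz representation theorem, $S(t,s)f(x)=\int f(y)\,P_{t,s}(x,dy)$ for random probability measures $P_{t,s}(x,\cdot)$. Assertion (3) says that these measures are H\"older continuous in $(t,x)$ for the total variation norm.

\begin{remark}\label{rem:Linfty}
If $g:\OO\to L^2(\T^d)$ is $\F_s$-measurable and $|g|\leq m$, then a.s.\ $[u^{s,g}]_{\alpha,s+\tau}\leq K\tau^{-d-3}m$. This follows from (3) by mollifying $g$ and using \eqref{eq:L2}.
\end{remark}

The following lemma removes the dependence of null sets on the data. It is the usual bound of the norm of a vector measure by its variation (see \cite{DU}), applied under the expectation.

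\begin{lemma}\label{lem:partition}
For each $\omega$ let $N(\omega,\cdot):C(\T^d)\to[0,\infty]$ be a lower semicontinuous seminorm. Assume that $N(\cdot,f)$ is measurable and $\E N(f)\leq C_0\|f\|_{L^1}$ for all $f\geq0$. Then there is a random variable $N^*$ with $\E N^*\leq C_0$ such that a.s.
\[N(f)\leq N^*\|f\|_\infty\qquad\text{for all }f\in C(\T^d).\]
\end{lemma}

\begin{proof}
For each $n$ let $(f^n_j)_j$ be a finite continuous partition of unity with $f_j^n$ supported in a ball $B_{1/n}(x_j^n)$. Put $N^*=\liminf_n\sum_jN(f_j^n)$. By Fatou's lemma, $\E N^*\leq C_0$. For every $f$ we have $\sum_jf(x_j^n)f_j^n\to f$ uniformly, and the claim follows from lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $\mathcal D$ be the set of real trigonometric polynomials with rational coefficients. For $f\in\mathcal D$ let $U^f(s)$ be the function on $[0,T]\times\T^d$ which equals $f$ up to time $s$ and $u^{s,f}$ afterwards. By Proposition \ref{prop:L1} and \eqref{eq:disp2} it is a.s.\ continuous. For $s<s'$ the comparison principle gives
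\[\|U^f(s)-U^f(s')\|_\infty\leq\sup_{[s,s']\times\T^d}|u^{s,f}-f| .\]
By \eqref{eq:disp2} and Kolmogorov's criterion, $U^f$ has a version with paths in the space $C^{1/4}([0,T];C([0,T]\times\T^d))$. Its H\"older constant $K_f$ satisfies $\E K_f\leq C\Lip(f)$.

Outside one null set the following holds for all rational $s$, and then by continuity for all $s$. The map $f\mapsto U^f(s)$ is $\mathbb Q$-linear on $\mathcal D$, one has $\min f\leq U^f(s)\leq\max f$, and $U^f(s)(t)=f$ for $t\leq s$. Hence $S(t,s)f=U^f(s)(t)$ extends to a strongly continuous family of Markov operators with $S(s,s)=I$. On the null set we put $S=I$.

The identity $S(\cdot,s)f=u^{s,f}$ holds a.s.\ for $f\in\mathcal D$, and hence for $\F_s$-measurable $f$ with values in $\mathcal D$. By uniform approximation and comparison it holds for all $\F_s$-measurable $f$. Taking $f=S(s,r)g$ with $g\in\mathcal D$ and using uniqueness, we obtain $S(t,s)S(s,r)=S(t,r)$ for rational $r\leq s$ and all $t\geq s$. Continuity completes the proof of (1).

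For $f\in\mathcal D$ we have $\|S(t,s)f-f\|_\infty\leq K_f(t-s)^{1/4}$. Applying this to $\cos2\pi y_i$ and $\sin2\pi y_i$, we obtain an integrable $K'$ such that
\[\int|x-y|^2P_{t,s}(x,dy)\leq\sum_{i=1}^d\int\big(1-\cos2\pi(x_i-y_i)\big)P_{t,s}(x,dy)\leq K'(t-s)^{1/4}.\]
Now (2) follows from the Cauchy--Schwarz inequality.

For (3), apply Lemma \ref{lem:partition} to $N(f)=[S(\cdot,s)f]_{\alpha,s+\tau}$. By Proposition \ref{prop:L1} this gives $N^*_{s,\tau}$ with $\E N^*_{s,\tau}\leq C\tau^{-(d+1)/2}$. Hence
\[K''=\sum_{n\geq1}2^{-n(d+3)}\sum_{s\in2^{-n}\mathbb Z\cap[0,T)}N^*_{s,2^{-n}}\]
satisfies $\E K''\leq C$. Given $s$ and $\tau$ with $s+\tau\leq T$, choose $n$ with $\tau/4<2^{-n}\leq\tau/2$ and $s'\in2^{-n}\mathbb Z\cap[s,s+2^{-n}]$. For $t\geq s+\tau$ we have $S(t,s)f=S(t,s')S(s',s)f$. Therefore
\[[S(\cdot,s)f]_{\alpha,s+\tau}\leq N^*_{s',2^{-n}}\|f\|_\infty\leq K''(4/\tau)^{d+3}\|f\|_\infty.\qedhere\]
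\end{proof}

\section{Harnack's inequality}

In the next theorem the coefficients need not be periodic and no boundary condition is imposed. Throughout this section constants may also depend on $O,O',t_1,t_2,t_3$.

\begin{theorem}\label{thm:harnack}
Let $O\subseteq\R^d$ be bounded, open and connected, let $O'\Subset O$ be open, and let $0<t_1<t_2<t_3<T$. There is a random variable $H\geq1$, with $\|\log H\|_{L^p(\OO)}\leq C_p$ for all $p<\infty$, such that every nonnegative solution $u$ on $[0,T]\times O$ satisfies a.s.
\[\sup_{[t_1,t_2]\times O'}u\leq H\inf_{[t_3,T]\times O'}u .\]
\end{theorem}

\begin{remark}
The constant $H$ need not be integrable, even for constant coefficients. For each $\theta\in\mathbb Q$, the function $\exp(\theta(x+w_t)+\theta^2t/2)$ solves $du=u_{xx}\,dt+u_x\,dw$. Optimizing over $\theta$ gives $H\geq\exp\big((w_T-w_{t_1})^2/(2(T-t_1))\big)$, and hence $\E H=\infty$.
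\end{remark}

As in the deterministic argument of Landis and of Krylov and Safonov \cite{KS}, we combine a lower bound with an oscillation bound. In both bounds the random constants are independent of the solution.

\begin{lemma}\label{lem:lower}
Let $O''\Subset O$ be open. There is an $r_*\in(0,\frac12)$ with the following property. For $s\in[0,t_2]$, $y\in O''$ and $0<r\leq r_*$ there is a random variable $\Xi(s,y,r)\geq0$, with $\|\Xi(s,y,r)\|_{L^p(\OO)}\leq C_{p,O''}\log(1/r)$ for all $p<\infty$, such that every nonnegative solution satisfies a.s.
\[\inf_{[t_3,T]\times O''}u\geq e^{-\Xi(s,y,r)}\inf_{B_r(y)}u(s).\]
\end{lemma}

\begin{proof}
Suppose that $B_{4\varrho}(x)\subseteq O$. Let $z$ be the solution on $[t,t+4\varrho^2]\times B_{4\varrho}(x)$ with zero Dirichlet condition and $z(t)=\one_{B_\varrho(x)}$. By Lemma \ref{lem:comp}, $0\leq z\leq1$. Let $\xi$ be the random variable associated with $z$ in Lemma \ref{lem:growth}. For rational $c>0$ we have $(cz-u)^+\leq cz$, so $(cz-u)^+$ takes values in $H_0^1$. Applying Lemma \ref{lem:comp} to all these differences, we obtain, up to time $T$,
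\begin{equation}\label{eq:spread}
u\geq e^{-\xi}\inf_{B_\varrho(x)}u(t)\qquad\text{on }[t+\varrho^2/2,t+4\varrho^2]\times B_{2\varrho}(x).
\end{equation}

Choose a compact set $\Gamma\subseteq O$ and $L<\infty$ such that any two points of $O''$ are joined in $\Gamma$ by a path of length at most $L$. Take $r_*$ so small that $4r_*<\dist(\Gamma,\partial O)$ and $4r_*^2+Lr_*<t_3-t_2$. We use \eqref{eq:spread} repeatedly, advancing time by $\varrho^2$ in each step.

First keep the centre $y$ and take $\varrho=r,2r,4r,\dots$ until the radius is at least $r_*$. This takes at most $C\log(1/r)$ steps and time at most $2r_*^2$. From then on take $\varrho=r_*$. In each step the centre may be moved by $r_*$ along a path in $\Gamma$, so any given $x\in O''$ is reached before time $t_3-r_*^2$. A bounded number of further steps with centre $x$ gives a lower bound on $[t_3,T]\times B_{r_*}(x)$. Do this for finitely many $x$ whose balls cover $O''$, and let $\Xi(s,y,r)$ be the sum of all the variables $\xi$ that were used.
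\end{proof}

\begin{lemma}\label{lem:osc}
Let the coefficients be periodic and let $K$ be as in Theorem \ref{thm:flow}. Let $0<\varrho\leq\frac14$, $0<h\leq1$, $h\leq t\leq T$ and $0<r\leq\min\{\varrho,h/2\}$. Let $u$ be a solution on $Q=[t-h,t]\times B_\varrho(y)$. Then a.s.\ on the event $\{Kh^{1/8}\leq\varrho/4\}$,
\[\osc_{[t-r,t]\times B_r(y)}u\leq CK\Big(h^{-d-3}r^\alpha+\frac{r+h^{1/8}}\varrho\Big)\sup_Q|u| .\]
\end{lemma}

\begin{proof}
Put $s=t-h$. Fix a rational $m>0$ and work on the event that $Kh^{1/8}\leq\varrho/4$ and $\sup_Q|u|\leq m$. Let $g$ be $u(s)\one_{B_\varrho(y)}$ truncated at $\pm m$, and let $v=u^{s,g}$. Put $f=|\cdot-y|/\varrho$ and $z=S(\cdot,s)f\geq0$. By Theorem \ref{thm:flow}(2),
\[|z-f|\leq Kh^{1/8}/\varrho\leq\tfrac14\qquad\text{on }Q.\]
Hence $z\geq\frac12$ where $|x-y|\geq\frac34\varrho$. Since $|u-v|\leq2m$, the two solutions $\pm(u-v)-4mz$ are nonpositive near the lateral boundary of $Q$. They are also nonpositive at time $s$. By Lemma \ref{lem:comp}, $|u-v|\leq4mz$ on $Q$.

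On $[t-r,t]\times B_r(y)$ we have $z\leq(r+Kh^{1/8})/\varrho$. By Remark \ref{rem:Linfty}, the oscillation of $v$ there is at most $CKh^{-d-3}r^\alpha m$. The result follows on letting $m$ decrease to $\sup_Q|u|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
After a dilation and a translation we may assume $O\subseteq B_{1/4}(0)$. Put $a=\lambda I$ and $b=0$ on the rest of the unit cube centred at $0$, and extend periodically. Then Theorem \ref{thm:flow} applies.

Choose an open set $O''$ with $O'\Subset O''\Subset O$, and let $r_*$ be as in Lemma \ref{lem:lower}. Fix $0<\delta<\min\{t_1,r_*,\dist(O',\partial O'')\}$. For $n\geq1$ put
\[\delta_n=\frac{\delta n}{n+1},\qquad\varrho_n=\delta_{n+1}-\delta_n,\qquad Q_n=[t_1-\delta_n,t_2]\times\{x:\dist(x,O')<\delta_n\}.\]
Let $u$ be a nonnegative solution, $m_n=\sup_{Q_n}u$ and $I=\inf_{[t_3,T]\times O'}u$. By \cite[Theorem 2.1]{DG17}, solutions are a.s.\ bounded on compact subsets of $(0,T]\times O$. Thus $\sup_nm_n<\infty$ a.s.

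Fix an integer $\ell\geq1$ and put
\[h_n=\varrho_n^{8(\ell+1)},\qquad r_n=h_n^{(d+4)/\alpha}.\]
Cover $Q_n$ by a nonrandom family $\mathcal C_n$ of at most $Cr_n^{-d-1}$ cylinders $[t-r_n,t]\times B_{r_n}(y)$ with $(t,y)\in Q_n$. For each of them, $[t-h_n,t]\times B_{\varrho_n}(y)\subseteq Q_{n+1}$. By Lemma \ref{lem:osc}, the oscillation of $u$ over each cylinder in $\mathcal C_n$ is at most $CK\varrho_n^\ell m_{n+1}$, provided that $K\varrho_n^\ell\leq\frac14$. Since $\varrho_n\leq n^{-2}$, there is a random integer $1\leq N\leq CK^{1/(2\ell)}$, independent of $u$, such that all these oscillations are at most $\frac12m_{n+1}$ for $n\geq N$.

Let $n\geq N$. On some cylinder in $\mathcal C_n$ the supremum of $u$ is at least $m_n$. Thus $u\geq m_n-\frac12m_{n+1}$ on that cylinder, and in particular on its top slice. Let $\Xi_n$ be the maximum of $\Xi(t,y,r_n)$ over $\mathcal C_n$. Lemma \ref{lem:lower} gives
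\begin{equation}\label{eq:iter}
m_n\leq\tfrac12m_{n+1}+e^{\Xi_n}I,\qquad n\geq N .
\end{equation}
The numbers $r_n$ decay polynomially in $n$. Hence for all $p$ which are large enough in terms of $\ell$,
\[\|\Xi_n\|_{L^p(\OO)}\leq C_pr_n^{-(d+1)/p}\log(1/r_n)\leq C_{p,\ell}\,n^{1/4}.\]
It follows that $\Xi=\sup_nn^{-1/2}\Xi_n$ satisfies $\|\Xi\|_{L^p(\OO)}\leq C_{p,\ell}$ for all $p<\infty$.

We iterate \eqref{eq:iter}, using that $(m_n)$ is bounded and $\Xi\sqrt{N+j}\leq\Xi\sqrt N+\Xi^2+j/4$. This gives
\[\sup_{[t_1,t_2]\times O'}u\leq m_N\leq\sum_{j\geq0}2^{-j}e^{\Xi\sqrt{N+j}}I\leq H_\ell I,\qquad H_\ell:=3\exp\big(\Xi\sqrt N+\Xi^2\big).\]
The variable $H_\ell$ does not depend on $u$. Since $\E K\leq C$, we have $\|\sqrt N\|_{L^{4\ell}(\OO)}\leq C$, and so $\|\log H_\ell\|_{L^{2\ell}(\OO)}\leq C_\ell$. Therefore $H=\inf_\ell H_\ell$ has the required properties.
\end{proof}

On the torus we obtain two-sided kernel bounds, in which Lebesgue measure is replaced by the random probability measure
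\[\mu_{t,s}=\int_{\T^d}P_{t,s}(x,\cdot)\,dx .\]

\begin{corollary}\label{cor:kernel}
For almost all $\omega$ and all $0\leq s<t\leq T$ there is an $H<\infty$ such that $\max S(t,s)f\leq H\min S(t,s)f$ for all continuous $f\geq0$. In particular,
\[H^{-1}\mu_{t,s}\leq P_{t,s}(x,\cdot)\leq H\mu_{t,s},\qquad x\in\T^d.\]
\end{corollary}

\begin{proof}
First fix rational $s<t$. Apply Theorem \ref{thm:harnack} on the interval $[s,t]$, with $O'\supseteq[0,1]^d$, to $S(\cdot,s)f$, where $f$ runs through a countable dense set of nonnegative functions. This gives, a.s.\ and for all $f\geq0$,
\[\max S(t,s)f\leq\max S(t_1,s)f\leq H\min S(t,s)f.\]
For general $s<t$ choose rationals $s\leq s'<t'\leq t$ and write $S(t,s)=S(t,t')S(t',s')S(s',s)$. The outer factors are Markov operators, so the constant for $(t',s')$ also works for $(t,s)$.
\end{proof}

\section{Singular kernels}

We now show that $\mu_{t,s}$ cannot be replaced by Lebesgue measure in Corollary \ref{cor:kernel}.

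\begin{theorem}\label{thm:singular}
Let $d\geq1$ and $\e\in(0,1)$. There are nonrandom continuous vector fields $b_1,b_2$ on $\R_+\times\T^d$, smooth for $t>0$ and with $|b_1|^2+|b_2|^2\leq\e^2$, such that for the equation
\[du=\Delta u\,dt+b_1\cdot\nabla u\,dw^1+b_2\cdot\nabla u\,dw^2\]
the following assertions hold:
\begin{enumerate}[{\rm (1)}]
\item Almost surely, $P_{t,0}(x,\cdot)$ is singular with respect to Lebesgue measure for all $t\in(0,T]$ and $x\in\T^d$.
\item For $t\in(0,T]$ and $p\in[1,\infty)$ there is no family of bounded operators $R(\omega):L^p(\T^d)\to L^1(\T^d)$ such that $Rf=u^{0,f}(t)$ a.s.\ for each $f\in C(\T^d)$.
\end{enumerate}
\end{theorem}

The proof uses size-biasing, as in the study of multiplicative cascades.

\begin{proof}
Fix $0\neq\varphi\in C_c^\infty(\frac14,1)$ with $0\leq\varphi\leq1$. For $j\geq0$ and $t\in(4^{-j-1},4^{-j}]$ put
\[\nu(t)=2\pi\big\lceil2^j(j+1)^{-1/4}\big\rceil,\qquad\sigma(t)=\e(j+1)^{-1/4}\varphi(4^jt).\]
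For $t=0$ and for $t>1$ put $\nu(t)=2\pi$ and $\sigma(t)=0$. Define
\[b_1=\sigma(t)\cos(\nu(t)x_1)e_1,\qquad b_2=\sigma(t)\sin(\nu(t)x_1)e_1 .\]
These fields have the stated regularity, and \eqref{eq:par} holds with $\lambda=\frac12$ and $\Lambda=1$. With $\kappa=\sigma\nu$ we have
\begin{equation}\label{eq:choice}
\int_0^\tau\kappa^2\,dt=\infty\quad\text{for all }\tau>0,\qquad\lim_{t\downarrow0}t\nu(t)^2=0.
\end{equation}

Fix $t_*\in(0,T]$ and write $\mu=\mu_{t_*,0}$. Let $r<\min\{\frac12,\sqrt{t_*}\}$, and let $f\geq0$ be continuous, nonzero and supported in $B_r(y)$. Put $u=S(\cdot,0)f$ and $m_t=\int u(t)$. Then $m$ is a bounded martingale with $m_{t_*}=\mu(f)$, and it is strictly positive by Lemma \ref{lem:lower}. Integration by parts gives
\[dm=\kappa\Big(\int u\sin(\nu x_1)\Big)\,dw^1-\kappa\Big(\int u\cos(\nu x_1)\Big)\,dw^2 .\]
For $t\geq r^2$ consider
\[Z_t=\int_{r^2}^t\kappa\big(\sin(\nu y_1)\,dw^1-\cos(\nu y_1)\,dw^2\big),\qquad A=\lb Z\rb_{t_*}=\int_{r^2}^{t_*}\kappa^2\,dt .\]
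Then $d\lb m,Z\rb=\kappa^2c_t\,dt$, where $c_t=\int u(t)\cos(\nu(t)(x_1-y_1))\leq m_t$. Since $\E u(t)=e^{t\Delta}f$, for $t\geq r^2$ we have
\[\E(m_t-c_t)\leq\tfrac12\nu(t)^2(r^2+2t)\,m_0\leq\tfrac32t\nu(t)^2m_0 .\]

Let $\widetilde\P$ have density $m_{t_*}/m_0$ with respect to $\P$. By Girsanov's theorem, $Z-\int_{r^2}^\cdot\kappa^2c/m\,dt$ is a $\widetilde\P$-martingale with the same quadratic variation as $Z$. Therefore
\[\widetilde\E|Z_{t_*}-A|\leq A^{1/2}+\int_{r^2}^{t_*}\kappa^2\,\frac{\E(m_t-c_t)}{m_0}\,dt\leq A^{1/2}+\frac32\int_{r^2}^{t_*}\kappa^2t\nu^2\,dt .\]
By \eqref{eq:choice}, $A\to\infty$ as $r\downarrow0$, and the right-hand side is $o(A)$. Also $\P(Z_{t_*}>A/2)\leq4/A$. Consequently,
\[\E\min\Big\{\mu(f),\int f\Big\}\leq m_0\widetilde\P(Z_{t_*}\leq A/2)+m_0\P(Z_{t_*}>A/2)\leq\eta(r)\int f,\]
where $\eta(r)\to0$ as $r\downarrow0$, and $\eta$ does not depend on $f$ or $y$.

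Let $(f_j)$ be a finite continuous partition of unity subordinate to balls of radius $r$. Summing the last estimate gives
\begin{equation}\label{eq:overlap}
\E\sum_j\min\Big\{\mu(f_j),\int f_j\Big\}\leq\eta(r).
\end{equation}
The sum dominates the total mass of the minimum of $\mu$ and Lebesgue measure. Hence $\mu$ is a.s.\ singular. This holds simultaneously for all rational $t_*$. For $t>t_*$, Corollary \ref{cor:kernel} and the evolution property give $P_{t,0}(x,\cdot)\leq H\mu_{t_*,0}$, which proves (1).

If $R$ were as in (2), then a.s.\ $|\mu_{t,0}(f)|\leq\|R\|\,\|f\|_{L^p}$ for all $f$ in a countable dense subset of $C(\T^d)$. Then $\mu_{t,0}$ would have a density in $L^{p'}$, which is impossible.
\end{proof}

\section{Nonadapted initial values}

Since $S$ is defined pathwise, it can be applied to initial values which depend on the whole path of the noise. The next result shows that the process so obtained still satisfies the equation.

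\begin{theorem}\label{thm:forward}
Let $u_0:\OO\to C(\T^d)$ be $\F$-measurable and put $u(t)=S(t,0)u_0$. Almost surely, $u$ is continuous on $[0,T]\times\T^d$ with $u(0)=u_0$, and for every $s\in(0,T)$ it belongs to $C^\alpha([s,T]\times\T^d)\cap L^2(s,T;H^1(\T^d))$. For $0<s<t\leq T$ and $\phi\in C^\infty(\T^d)$, the process $\one_{[s,t]}(\lb b_k\cdot\nabla u,\phi\rb)_{k\geq1}$ is forward integrable, and a.s.
\[\lb u(t),\phi\rb-\lb u(s),\phi\rb=-\int_s^t\lb a\nabla u,\nabla\phi\rb\,dr+\sum_k\int_s^t\lb b_k\cdot\nabla u,\phi\rb\,d^-w^k .\]
\end{theorem}

The process $u$ is the uniform limit of the solutions for countably valued approximations of $u_0$. We make no claim of uniqueness among all nonadapted processes.

\begin{proof}
Continuity and H\"older continuity follow from Theorem \ref{thm:flow}. Fix $s$, $t$ and $\phi$. Constants may depend on them. The seminorm
\[N_0(f)=\|\nabla S(\cdot,0)f\|_{L^2((s,T)\times\T^d)}\]
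is lower semicontinuous. By Proposition \ref{prop:L1} and Lemma \ref{lem:partition}, a.s.\ $N_0(f)\leq N_0^*\|f\|_\infty$ for all $f$, where $\E N_0^*\leq C$. In particular $u\in L^2(s,T;H^1(\T^d))$.

Outside a null set we can therefore define, for all $f\in C(\T^d)$ simultaneously,
\begin{align*}
G^f&=\one_{[s,t]}\big(\lb b_k\cdot\nabla S(\cdot,0)f,\phi\rb\big)_{k\geq1},\\
R(f)&=\lb S(t,0)f-S(s,0)f,\phi\rb+\int_s^t\lb a\nabla S(r,0)f,\nabla\phi\rb\,dr .
\end{align*}
Both are linear in $f$, with $\|G^f\|_{L^2(0,T;\ell^2)}\leq CN_0(f)$ and $|R(f)|\leq C(1+N_0^*)\|f\|_\infty$. We have to show that $I^-(G^{u_0},n)\to R(u_0)$ in probability.

For nonrandom $f$ the process $G^f$ is adapted and $R(f)$ is its It\^o integral. By Section \ref{ss:forward}, $I^-(G^f,n)\to R(f)$ in probability. Both sides are defined pathwise, so the same holds when $f$ is replaced by a countably valued random variable.

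The seminorms $N_n(f)=|I^-(G^f,n)|$ are a.s.\ continuous. By \eqref{eq:Davis} and Proposition \ref{prop:L1}, $\E N_n(f)\leq C\|f\|_{L^1}$ for $f\geq0$, uniformly in $n$. Lemma \ref{lem:partition} gives $N_n(f)\leq N_n^*\|f\|_\infty$ for all $f$, with $\sup_n\E N_n^*\leq C$.

Given $\e>0$, choose a countably valued $v_0$ with $\|u_0-v_0\|_\infty\leq\e$ on $\OO$. Then
\[|I^-(G^{u_0},n)-R(u_0)|\leq|I^-(G^{v_0},n)-R(v_0)|+\e\big(N_n^*+C(1+N_0^*)\big).\]
The first term tends to zero in probability, and the second has expectation at most $C\e$. Since $\e$ was arbitrary, the proof is complete.
\end{proof}

\begin{remark}
For adapted initial values the solution depends continuously on $u_0$ in $L^2$, by \eqref{eq:L2}. For nonadapted ones this fails. In the situation of \eqref{eq:overlap}, let $u_0^r$ be the sum of those $f_j$ for which $\mu(f_j)>\int f_j$. Then $0\leq u_0^r\leq1$, and both $\int u_0^r$ and $\mu(1-u_0^r)$ have expectation at most $\eta(r)$. Hence $u_0^r\to0$ in $L^2(\OO\times\T^d)$ as $r\downarrow0$. By Corollary \ref{cor:kernel}, however, $\|S(t_*,0)u_0^r-1\|_\infty\to0$ in probability.
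\end{remark}

\end{document}
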